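# Schwinger's pair-creation formula for slowly varying electromagnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantized Dirac field in 3+1 dimensions, without any cutoff, in a slowly varying electromagnetic field of arbitrary strength. For a generic compactly supported profile we find the asymptotic distribution of the pair-creation probabilities. This proves the Schwinger–Nikishov formula for the number of pairs and determines the counting statistics. Below a profile-dependent multiple of the critical field, it also proves Schwinger's series for the vacuum persistence probability. The genericity hypothesis is an explicit condition on classical trajectories, and we show that it cannot be dropped.

## 1. Introduction and results

Hainzl [H] proved that the static Dirac vacuum becomes charged when an eigenvalue dives into the continuum, and interpreted this as pair production. The underlying question is dynamical: how many pairs does a strong field create, and with what probability does the vacuum survive? Heisenberg–Euler [HE], Schwinger [Sc] and Nikishov [Ni] computed the answer for constant fields. For slowly varying fields, physicists integrate the constant-field rates over space-time. This is the *locally constant field approximation*, which has been tested numerically, for example in [SAPS].

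### Previous rigorous results

- Following Nenciu [Ne], Pickl and Dürr [PD] proved adiabatic pair creation when one bound-state level crosses the gap. See [CJKN] for a related model.
- Sabin [Sa] estimated static pair creation in a mean-field model.
- The mathematical treatments of Schwinger's formula that I know, such as [Ha], concern spatially uniform fields, where the problem reduces to ordinary differential equations.
- Fermanian Kammerer [FK] proved a Landau–Zener formula for two-scale Wigner measures of one-particle solutions of the Dirac equation.
- In the scaling used below, Gravejat, Lewin and Séré [GLS] derived the Pauli–Villars-regularized Euler–Heisenberg energy for static, purely magnetic fields. Such fields create no pairs.

To my knowledge, the pair-creation formulas have not been proved for general fields depending on both space and time. That is done here.

### Setting

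Set $\hbar=c=1$, absorb the charge into the potential, and fix the mass $m>0$. Let $A=(V,\mathbf A)\in C_c^\infty(\mathbb R^4;\mathbb R^4)$ be a function of $X=(T,\mathbf X)$. Its field is $F=(E,B)=(-\nabla V-\partial_T\mathbf A,\operatorname{curl}\mathbf A)$.

For $0<\varepsilon\le1$, the potential $A_\varepsilon(t,x)=\varepsilon^{-1}A(\varepsilon t,\varepsilon x)$ has field $F(\varepsilon t,\varepsilon x)$. On $L^2(\mathbb R^3;\mathbb C^4)$ put
$$H(t)=\alpha\cdot\boldsymbol\pi(t)+\beta m+V_\varepsilon,\qquad \boldsymbol\pi=-i\nabla-\mathbf A_\varepsilon .$$
Let $U(t,s)$ be the propagator, $S$ the scattering operator, and $P_\pm$ the positive and negative spectral projections of the free operator $H_0$.

The operators $P_\pm SP_\mp$ are Hilbert–Schmidt; this is known and is reproved below. Hence $S$ lifts to Fock space [T, Ch. 10]. Let $\nu_j\in[0,1]$ be the eigenvalues of $P_-S^*P_+SP_-$. The image of the vacuum is quasi-free, and its number of pairs $\mathcal N$ satisfies
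$$\mathbb E\,z^{\mathcal N}=\prod_j\bigl(1+(z-1)\nu_j\bigr). \tag{1}$$
In particular, the vacuum persistence probability is $\mathbb P(\mathcal N=0)=\prod_j(1-\nu_j)$.

Define $\mathcal E,\mathcal B\ge0$ by $\mathcal E^2-\mathcal B^2=|E|^2-|B|^2$ and $\mathcal E\mathcal B=|E\cdot B|$. Put
$$w_n(F)=\frac{\mathcal E\mathcal B}{4\pi^2}\coth\Bigl(\frac{n\pi\mathcal B}{\mathcal E}\Bigr)e^{-n\pi m^2/\mathcal E},\qquad W_n=\int_{\mathbb R^4}w_n(F(X))\,dX,\qquad W=\sum_{n\ge1}\frac{W_n}n ,$$
with $w_n$ extended by continuity. The series $\sum_n w_n/n$ is Schwinger's expression for twice the imaginary part of the Euler–Heisenberg Lagrangian.

Pairs are born in $\Omega=\{X:\mathcal E(F(X))>0\}$, and on the macroscopic scale they move as massless particles. A *trajectory* is a solution, with $\mathbf p\ne0$ and $\sigma=\pm1$, of
$$\dot{\mathbf X}=\sigma\,\mathbf p/|\mathbf p|,\qquad \dot{\mathbf p}=E+\dot{\mathbf X}\times B. \tag{2}$$
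It *stops* if $\mathbf p\to0$ at a finite later time. It is *born at* $X_0=(T_0,\mathbf X_0)$ if $(\mathbf X,\mathbf p)\to(\mathbf X_0,0)$ as $T\downarrow T_0$.

Let $\mathcal R(A)$ be the set of $X_0\in\Omega$ at which a trajectory is born that later stops. We call $A$ **non-returning** if $\mathcal R(A)$ has Lebesgue measure zero. This is analogous to the non-periodicity condition of Duistermaat and Guillemin [DG].

**Theorem 1.** For every $A$, $\ \mathbb E\mathcal N=O(\varepsilon^{-4})$. If $A$ is non-returning, the following hold as $\varepsilon\to0$.

**(a)** For every $m>0$ and $n\geq 1$, $\ \varepsilon^4\sum_j\nu_j^n\to W_n$. In particular,
$$\varepsilon^4\,\mathbb E\mathcal N\longrightarrow\int\frac{\mathcal E\mathcal B}{4\pi^2}\coth\Bigl(\frac{\pi\mathcal B}{\mathcal E}\Bigr)e^{-\pi m^2/\mathcal E}\,dX .$$

**(b)** For every $m>0$ and $0<z\le2$,
$$\varepsilon^4\log\mathbb E z^{\mathcal N}\to-\sum_{n\ge1}(1-z)^nW_n/n .$$
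The variable $\varepsilon^2(\mathcal N-\mathbb E\mathcal N)$ is asymptotically normal with variance $W_1-W_2$. The upper and lower limits of $\varepsilon^4\log\mathbb P(\mathcal N\le\delta\varepsilon^{-4})$ both tend to $-W$ as $\delta\downarrow0$.

**(c)** There is $m_0(A)$ such that for every $m\ge m_0(A)$ Schwinger's formula holds:
$$\varepsilon^4\log\mathbb P(\mathcal N=0)\longrightarrow-W .$$

The condition in (c) says that the field is at most a fixed multiple of the critical field $m^2$. For stronger fields, (b) gives $\limsup\varepsilon^4\log\mathbb P(\mathcal N=0)\le-W$. I do not prove the matching lower bound in that range.

**Theorem 2.** Let $K\subset\mathbb R^4$ be compact and convex, with nonempty interior. Non-returning potentials form a residual, hence dense, subset of the Fréchet space $C_K^\infty$ of smooth potentials supported in $K$. The same holds in the subspace $\mathbf A=0$.

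The approximation is false without such a hypothesis. It fails for a spherically symmetric potential that is left on for a long time.

**Theorem 3.** Let $0\ne v\in C_c^\infty(\mathbb R^3)$ be real and radial. Let $\lambda$ be smooth, with $\lambda=0$ on $(-\infty,-1]$ and $\lambda=1$ on $[0,\infty)$. Take $\mathbf A=0$ and $V=\lambda(T)\lambda(\ell-T)v(\mathbf X)$ with $\ell\ge2$. Then, with $c,C>0$ independent of $\ell$,
$$W_1\ge c\ell,\qquad\text{but}\qquad\limsup_{\varepsilon\to0}\varepsilon^4\,\mathbb E\mathcal N\le C\ell^{1/2}.$$

### Plan and conventions

We study $Q=S^*P_+S-P_+$. Sections 2 and 3 use Schwinger's proper-time kernel, cut off before its first pole, to build an approximate vacuum. Its defect is smoothing and vanishes to infinite order where $\mathcal E=0$. This removes both the ultraviolet problem and the regions where particles can be trapped. Sections 4–6 show that defects at distant times are almost orthogonal. Section 7 deduces that the traces of powers of $Q$ are asymptotically local, and Section 8 identifies their densities.

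We write $\|\cdot\|_q$ for Schatten norms, with $\|\cdot\|_\infty=\|\cdot\|$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Heisenberg derivative is $\mathcal D=\partial_t+i[H(t),\cdot\,]$. For $t_-$ before the support of $A_\varepsilon$, put $U(t)=U(t,t_-)e^{-it_-H_0}$ and $\tilde Y(t)=U(t)^*Y(t)U(t)$.

In Sections 2–4, constants depend only on $m$, on bounds for the derivatives of $A$, and on the size of its support. In Lemmas 4 and 7 they do not depend on the duration of the field.

## 2. Gauge-covariant kernels

We use Schwinger's line-integral phase, as in the Wigner formalism of [BGR]. For a matrix-valued $k(X,z)$ with $z\in\mathbb R^3$, let $\operatorname{Op}(k)(t)$ have integral kernel
$$e^{i\Phi}\,k\bigl(\varepsilon t,\varepsilon\tfrac{x+y}2,z\bigr),\qquad z=x-y,\qquad \Phi=\int_0^1\mathbf A_\varepsilon(t,y+uz)\cdot z\,du .$$
Let $\bar E,B_1,B_2$ be the integrals over $u\in[0,1]$ of $E$, $uB$, $(1-u)B$, evaluated at $\varepsilon(t,y+uz)$. Differentiation gives
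$$\nabla_x\Phi-\mathbf A_\varepsilon(x)=z\times B_1,\qquad \nabla_y\Phi+\mathbf A_\varepsilon(y)=z\times B_2,\qquad \partial_t\Phi+V_\varepsilon(x)-V_\varepsilon(y)=-z\cdot\bar E. \tag{3}$$
Consequently
$$\mathcal D\operatorname{Op}(k)=\operatorname{Op}\Bigl(\mathcal L_{F(X)}k+\varepsilon\partial_Tk+\tfrac\varepsilon2\textstyle\sum_j\{\alpha_j,\partial_{X_j}k\}+\mathrm{err}\Bigr), \tag{4}$$
where
$$\mathcal L_Fk=\textstyle\sum_j[\alpha_j,\partial_{z_j}k]+im[\beta,k]-i(z\cdot E)k+\tfrac i2\{\alpha\cdot(z\times B),k\}.$$
The term "err" comes from replacing $\bar E,B_1,B_2$ by $E(X),B(X)/2,B(X)/2$. It is a sum of terms $z_iz_jk$ multiplied by smooth matrices of size $O(\varepsilon\|F\|_{C^1})$. These matrices vanish unless the segment $[x,y]$ meets the support of the field.

Call $b(X,z)$ *regular* if it is smooth, Schwartz in $z$, and supported over $\operatorname{supp}A$. Let $|b|$ denote a maximum of finitely many seminorms $\sup\langle z\rangle^M|(\varepsilon\partial_X)^\gamma\partial_z^\delta b|$. Their number may depend on the estimate in question. Fix $\omega\in C_c^\infty(\mathbb R^3)$ with $\int\omega=1$.

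**Lemma 4.** If $b$ is regular and $R=\operatorname{Op}(b)$, then for $q\in\{1,\infty\}$
$$\|\boldsymbol\pi^\gamma R\,\boldsymbol\pi^\delta\|_q\le C_{\gamma\delta}|b|\,\varepsilon^{-3/q},\qquad \|\omega(\cdot-x_0)R\|_1\le C|b|\langle\varepsilon x_0\rangle^{-4}.$$

*Proof.* By (3), multiplication by $\boldsymbol\pi$ on either side produces another regular kernel, so we may take $\gamma=\delta=0$. The operator norm bound is Schur's test.

Translate $(t,x_0)$ to the origin and gauge away the constant $A_\varepsilon(t,x_0)$. The potential is then $O(|x|)$ with bounded derivatives. So $\omega R$ has a Schwartz kernel with seminorms $O(|b|\langle\varepsilon x_0\rangle^{-4})$, which gives the second bound. Integrating it over $x_0$ gives the first for $q=1$. ∎

## 3. An approximate vacuum

Hats denote Fourier transforms in $z$. A symbol of order $-2$ is a function $a$ with $|\partial_\xi^\gamma a|\le C_\gamma\langle\xi\rangle^{-2-|\gamma|}$ for all $\gamma$.

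**Lemma 5.** There are kernels $G_F(z)$ and $r_F(z)$, smooth in $F\in\mathbb R^6$ and with Hermitian Fourier transforms, such that $\mathcal L_FG_F=r_F$. Uniformly for bounded $F$:

1. $\hat G_0(\xi)=(\alpha\cdot\xi+\beta m)/(2\sqrt{\xi^2+m^2})$, and $\hat G_F-\hat G_0$ and all its $F$-derivatives are symbols of order $-2$.
2. Every Schwartz seminorm of every $\partial_F^\gamma r_F$ is $O(\mathcal E^M)$ for all $M$.

*Proof.* **Algebra.** For now let $z\in\mathbb R^{1+3}$, with the Minkowski product of signature $(+,-,-,-)$. Put
$$\gamma^0=\beta,\quad \gamma^j=\beta\alpha_j,\quad \gamma(w)=\gamma^\mu w_\mu,\quad F_{0j}=E_j,\quad F_{jk}=-\epsilon_{jkl}B_l .$$
The matrix $\mathsf F=(F^\mu{}_\nu)$ has eigenvalues $\pm\mathcal E,\pm i\mathcal B$. The matrix $\Xi=-\frac i2\gamma^\mu\gamma^\nu F_{\mu\nu}$ has eigenvalues $\pm\mathcal B\pm i\mathcal E$, and it satisfies $[\Xi,\gamma(w)]=-2i\gamma(\mathsf Fw)$.

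Define
$$\mathsf P^\pm_\mu=i\partial_\mu\pm\tfrac12F_{\mu\nu}z^\nu,\qquad \mathsf Lk=\gamma^\mu\mathsf P_\mu^+k,\qquad \mathsf Rk=(\mathsf P^-_\mu k)\gamma^\mu .$$
Then $\mathsf L$ and $\mathsf R$ commute, and $\mathsf L^2=\mathsf P^+\!\cdot\mathsf P^++\Xi$. For $s>0$ with $s\mathcal E\le1$, set
$$\mathsf C=\mathsf F\cot(s\mathsf F),\qquad c_s=\frac1{(4\pi s)^2}\,\frac{s\mathcal E}{\sin s\mathcal E}\,\frac{s\mathcal B}{\sinh s\mathcal B},\qquad K_s=c_s\,e^{-sm^2+z\cdot\mathsf Cz/4}\,e^{s\Xi}.$$

We have $\mathsf P^\pm K_s=\frac12(i\mathsf C\pm\mathsf F)z\,K_s$. Together with $\partial_s\mathsf C=-\mathsf C^2-\mathsf F^2$ and $\partial_s\log c_s=-\frac12\operatorname{tr}\mathsf C$, this gives
$$\partial_sK_s=(\mathsf L^2-m^2)K_s .$$
Moreover $e^{s\Xi}\gamma(w)=\gamma(e^{-2is\mathsf F}w)e^{s\Xi}$ and $e^{-2is\mathsf F}(i\mathsf C-\mathsf F)=i\mathsf C+\mathsf F$. Hence $\mathsf LK_s=\mathsf RK_s$. Therefore $Y_s=(\mathsf L+m)K_s$ satisfies
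$$(\mathsf L-m)Y_s=\partial_sK_s,\qquad(\mathsf R-m)Y_s=\partial_sK_s .$$
Conjugate the first equation by $\beta$ and subtract the second. The $z^0$-derivatives cancel. Restricting to $z^0=0$ from now on, we obtain
$$i\mathcal L_Fk_s=\partial_s(\beta K_s\beta-K_s),\qquad k_s:=Y_s\beta=\bigl(m+\tfrac12\gamma((i\mathsf C+\mathsf F)z)\bigr)K_s\beta. \tag{5}$$

Choose a smooth $\kappa$ with $\kappa=1$ on $[0,\frac12]$ and $\kappa=0$ on $[1,\infty)$. Define
$$G_F=\int_0^\infty\kappa(s\mathcal E)k_s\,ds,\qquad r_F=i\int_0^\infty\mathcal E\kappa'(s\mathcal E)(\beta K_s\beta-K_s)\,ds .$$
At the end we replace both by the kernels of the Hermitian parts of their Fourier transforms. This is allowed because $\mathcal L_F$ commutes with taking adjoints.

**Gaussian decay.** If $\mathcal E^2+\mathcal B^2>0$, Minkowski space is the orthogonal sum of a timelike plane on which $\mathsf F^2=\mathcal E^2$ and a spacelike plane on which $\mathsf F^2=-\mathcal B^2$. Let $z_\perp$ be the component of $z$ in the second plane. For $z^0=0$,
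$$-z\cdot\mathsf Cz=\mathcal E\cot(s\mathcal E)|z|^2+\bigl(\mathcal B\coth s\mathcal B-\mathcal E\cot s\mathcal E\bigr)(-z_\perp\!\cdot z_\perp)\ \ge\ \cot(1)\,|z|^2/s .$$
By continuity, the lower bound also holds when $\mathcal E=\mathcal B=0$.

**Large $s$.** Let $s\ge1$ and $s\mathcal E\le1$. The functions $\mathsf C$, $e^{s\Xi}$ and
$$(4\pi s)^2c_s=\exp\bigl(\tfrac12\operatorname{tr}\log(s\mathsf F/\sin s\mathsf F)\bigr)$$
extend holomorphically in $F$. Eigenvalues of $4\times4$ matrices are Hölder continuous with exponent $\frac14$. So a complex change of $F$ of size $cs^{-4}$ moves the eigenvalues of $s\mathsf F$ and $s\Xi$ by at most $\frac14$. At distance $\frac14$ from the spectrum, the resolvents are $O(s^3)$.

On this complex neighbourhood, therefore,
$$\|\mathsf C\|\le Cs^3,\qquad \|e^{s\Xi}\|\le Cs^3e^{s\mathcal B},\qquad |c_s|\le Ce^{-s\mathcal B}.$$
By Cauchy's estimates, all $F$-derivatives of $\mathsf C$ and of $c_se^{s\Xi}$ are polynomially bounded in $s$. The same holds for $\kappa(s\mathcal E)$ and $\mathcal E\kappa'(s\mathcal E)$, since they are locally constant unless $\mathcal E\ge1/(2s)$.

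Thus every Schwartz seminorm of every $F$-derivative of either integrand is $O(s^Me^{-sm^2})$ for some $M$. The integral defining $r_F$ involves only $s\ge1/(2\mathcal E)$, so statement 2 follows.

**Small $s$.** For $s\le1$, scaling gives
$$\kappa(s\mathcal E)\hat k_s(\xi)=e^{-sm^2}\bigl(s^{-1}\Psi_1+ms^{-1/2}\Psi_0\bigr)(sF,\sqrt s\,\xi),$$
where the $\Psi_i$ are smooth in the first variable and Schwartz in the second. At $F=0$ we have $\hat k_s=(4\pi s)^{-1/2}e^{-s(\xi^2+m^2)}(\alpha\cdot\xi+\beta m)$, whose integral over $s>0$ is the stated $\hat G_0$.

Subtracting the value at $F=0$, or differentiating in $F$, gains a factor $s$. Statement 1 follows because, for $M$ large,
$$\int_0^1s^{|\gamma|/2}\langle\sqrt s\,\xi\rangle^{-M}ds\le C\langle\xi\rangle^{-2-|\gamma|}.$$

Finally, $e^{s\Xi}=1+O(s)$ gives $\|\beta K_s\beta-K_s\|_{L^1(\mathbb R^3)}=O(s^{1/2})$. So integrating (5) by parts produces no boundary term, and $\mathcal L_FG_F=r_F$. ∎

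Put $\Pi=\operatorname{Op}(G_{F(X)})$. For a real smooth function $\phi(X)$, put
$$R_\phi=\operatorname{Op}(\phi\,r_{F(X)}),\qquad Q_\phi=\int\tilde R_\phi(t)\,dt .$$
These operators are self-adjoint.

The inverse Fourier transform of a symbol of order $-2$ is bounded by $C_M|z|^{-1}\langle z\rangle^{-M}$. This applies to $G_F-G_0$, to $\partial_XG_{F(X)}$ and to $z_iz_jG_F$. The bound is integrable and square integrable, so (4) gives
$$\|\mathcal D\Pi-R_1\|\le C\varepsilon\|F\|_{C^1},\qquad\|\mathcal D\Pi-R_1\|_2\le C\varepsilon^{-1/2}. \tag{6}$$

Before and after the support of $A_\varepsilon$ we have $\Pi=P_+-\frac12$. Integrate $\frac d{dt}\langle\psi,\Pi\psi\rangle=\langle\psi,\mathcal D\Pi\,\psi\rangle$ along smooth, spatially compactly supported solutions, over a time $O(1/\varepsilon)$. This gives
$$Q=Q_1+Q',\qquad\|Q'\|\le C\|F\|_{C^1},\qquad\|Q'\|_2\le C\varepsilon^{-3/2}. \tag{7}$$

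## 4. Escape in momentum

Define
$$d(F)=\min_{|v|\le1}|E+v\times B| .$$
This function is Lipschitz. It vanishes exactly when $E\cdot B=0$ and $|E|\le|B|$, that is, when $\mathcal E=0$. Changing $E$ by an amount $d$ makes $\mathcal E$ vanish, and $\mathcal E^2$ is locally Lipschitz. Hence $\mathcal E^2\le Cd$, and Lemma 5(2) holds with $d^M$ in place of $\mathcal E^M$.

If $d>0$, let $\mathbf n$ be the direction of the minimizing vector $E+v\times B$. By convexity, $\mathbf n\cdot E-|\mathbf n\times B|\ge d$. Therefore, as matrices,
$$\mathbf n\cdot(E+\alpha\times B)\ge d .$$
Since $\mathcal D\boldsymbol\pi=E+\alpha\times B$, this is a positive commutator. We use it as in minimal velocity estimates [HSS].

Fix $X_0\in\Omega$, and let $d$ and $\mathbf n$ be those of $F(X_0)$. Let $D=D(X_0)$ be the ball about $X_0$ of radius $\rho=c_0d$, and let $kD$ be its concentric dilate by a factor $k$. Let $A_{\rm lin}$ be the first-order Taylor polynomial of $A$ at $X_0$. Put
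$$A'=A_{\rm lin}+\chi\bigl((X-X_0)/\rho\bigr)(A-A_{\rm lin}),$$
with a fixed cutoff $\chi$ chosen so that $A'=A$ on $10D$. Its field is
$$F'=F(X_0)+\rho\,\Psi\bigl((X-X_0)/\rho\bigr), \tag{8}$$
where $\Psi$ lies in a bounded subset of $C_c^\infty$. Fix $c_0$ so small that $\mathbf n\cdot(E'+\alpha\times B')\ge3d/4$ everywhere. Write $U'$ and $\boldsymbol\pi'$ for the propagator and kinetic momentum of $A'_\varepsilon$.

**Lemma 6.** Let $N\ge1$ and $\varepsilon\le\rho$. Let $\mathbf e$ be a unit vector and $a(t)=\mathbf e\cdot\boldsymbol\pi'(t)$. Suppose $v\in\mathbb R$ and $\mathbf e\cdot(E'+\alpha\times B')\ge v+C_N\varepsilon$ everywhere, with $C_N$ sufficiently large. Then for $t\ge s$ and $L\ge1$,
$$\bigl\|\mathbf 1\bigl(a(t)\le v(t-s)-L\bigr)\,U'(t,s)\,\langle a(s)\rangle^{-N}\bigr\|\le C_N'L^{1/2-N}.$$

*Proof.* Let $\Gamma=\mathcal Da=\mathbf e\cdot(E'+\alpha\times B')$. At a fixed time write $\Gamma=\int e^{ik\cdot x}\hat\Gamma(dk)$. By (8),
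$$\int|k|\langle k\rangle^{2N}|\hat\Gamma(dk)|\le C\varepsilon .$$

The operator $e^{i\mu a}$ is a translation by $\mu\mathbf e$ times a phase. Thus $g(a)e^{ik\cdot x}=e^{ik\cdot x}g(a+h)$, with $h=k\cdot\mathbf e$. On $C_c^\infty$ we also have $\mathcal De^{i\lambda a}=i\int_0^\lambda e^{i\mu a}\Gamma e^{i(\lambda-\mu)a}d\mu$.

Put $u(\lambda)=\langle\lambda\rangle^{-N}$ and $f(\lambda)=\int_\lambda^\infty u^2$. Fourier inversion for $f'$ gives
$$\mathcal Df(a)=\int\hat\Gamma(dk)\,e^{ik\cdot x}\,\frac{f(a+h)-f(a)}h=-u(a)\Bigl[\int\hat\Gamma(dk)\,e^{ik\cdot x}g_h(a)\Bigr]u(a),$$
where
$$g_h(\lambda)=\frac{\int_0^1u(\lambda+\theta h)^2d\theta}{u(\lambda)u(\lambda+h)},\qquad|g_h-1|\le C|h|\langle h\rangle^{2N}.$$
So the bracket equals $\Gamma+O(\varepsilon)$ in norm. The same holds for every translate of $f$.

It follows that $\mathcal Df\bigl(a(t)-v(t-s)+L\bigr)\le0$. To conclude, use $f(\lambda+L)\le CL^{1-2N}\langle\lambda\rangle^{2N}$ at time $s$, and $f\ge f(0)\mathbf 1_{(-\infty,0]}$ at time $t$. ∎

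Take $\mathbf e=\mathbf n$, $v=d/2$ and $L=d(t-s)/4$. For $\varepsilon\le c_Nd$ this yields
$$\|\langle a(t)\rangle^{-N}U'(t,s)\langle a(s)\rangle^{-N}\|\le C_N\langle d(t-s)\rangle^{1/2-N}. \tag{9}$$
For a constant field with $d>0$ there is no error term, so (9) holds with no restriction.

**Lemma 7.** Let $b,b'$ be regular, with $b$ supported over $D$. For $0\le t-s\le2\rho/\varepsilon$, $q\in\{1,\infty\}$ and every $N$,
$$\|\operatorname{Op}(b')(t)\,U(t,s)\operatorname{Op}(b)(s)\|_q\le C_N|b||b'|\,\varepsilon^{-3/q}\langle d(t-s)\rangle^{-N}.$$
If $\operatorname{supp}\phi\subset D$, then $\|Q_\phi\|\le Cd^{-1}|\phi r_F|$ and $\|Q_\phi\|_2\le C\varepsilon^{-2}|\phi r_F|$.

*Proof.* If $\varepsilon>c_Nd$, then $d(t-s)$ is bounded and Lemma 4 suffices.

Otherwise, choose cutoffs $\zeta_1,\zeta_2$ at scale $\rho$. Let $\zeta_1=1$ on $\frac32D$, with support in $2D$. Let $\zeta_2=1$ on $8D$, with support in $10D$. The decay of $b$ in $z$ gives
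$$\|(1-\zeta_1)\operatorname{Op}(b)\|\le C_N|b|(\varepsilon/\rho)^N\le C_N'|b|\langle d(t-s)\rangle^{-N}.$$
Finite propagation speed gives $U(t,s)\zeta_1=\zeta_2U'(t,s)\zeta_1$. For even $M$, Lemma 4 bounds $\|\operatorname{Op}(b')\zeta_2\langle a\rangle^M\|_q$ and $\|\langle a\rangle^M\zeta_1\operatorname{Op}(b)\|$. Now (9), with an even exponent $M>N$, gives the first claim.

The bound on $\|Q_\phi\|$ follows from the Cotlar–Stein lemma. The bound on $\|Q_\phi\|_2$ follows from
$$\|Q_\phi\|_2^2\le\iint\|\tilde R_\phi(t)\tilde R_\phi(s)\|_1\,ds\,dt .\qquad∎$$

Since $d(F(X))$ is Lipschitz, for small $c_0$ there is a locally finite Whitney partition of unity $\sum_j\chi_j=1$ on $\Omega$. Each $\chi_j$ is supported in a ball $D(X_j)$, these balls have bounded overlap, and $|\partial^\gamma\chi_j|\le C_\gamma d_j^{-|\gamma|}$, where $d_j=d(F(X_j))$.

Bounded overlap gives $\sum_j d_j^4\le C|\Omega|$. Lemma 5(2) gives $|\chi_jr_F|\le C_Md_j^M$ for every $M$. Hence
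$$Q_1=\sum_jQ_{\chi_j},\qquad\|Q_{\chi_j}\|+\varepsilon^2\|Q_{\chi_j}\|_2\le Cd_j^5. \tag{10}$$
Combining this with (7) and $d_j\le\|F\|_\infty$, we obtain, for **every** $A$,
$$\|Q\|_2\le C\varepsilon^{-2},\qquad\|Q\|\le C\|F\|_{C^1}. \tag{11}$$

## 5. Classical trajectories and proof of Theorem 2

**Lemma 8.** Let $A\in C_K^\infty$ and $X_0\in\Omega\setminus\mathcal R(A)$, and let $\mathbf n$ be as above. There are $\delta>0$ and a neighbourhood of $A$ with the following property. For potentials in that neighbourhood, no trajectory that starts within $\delta$ of $X_0$, with $|\mathbf p|\le\delta$ and $\mathbf n\cdot\mathbf p\ge0$, ever stops. This includes trajectories born there.

In particular, $\{(A,X):X\in\mathcal R(A)\}$ is relatively closed in $\{(A,X):X\in\Omega\}$.

*Proof.* Suppose there is a sequence of stopping trajectories with $\delta\to0$ and potentials tending to $A$. Near $X_0$ we have $\mathbf n\cdot\dot{\mathbf p}\ge d/2$. So $\mathbf n\cdot\mathbf p$ grows at least linearly for a fixed time after the start.

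The stopping points lie in $K$, because $\mathbf p$ is locally constant outside $K$. The curves are uniformly Lipschitz, so a subsequence converges. Up to the first later zero of its momentum, the limit solves (2). It is born at $X_0$ and stops, which is a contradiction. ∎

We need two further facts.

**(I) Only finitely many trajectories are born at each $X_0\in\Omega$.** On such a trajectory, $|\mathbf p|\asymp T-T_0$ near $T_0$. Put $d\tau=dT/|\mathbf p|$ and $u=(|\mathbf p|,\sigma\mathbf p)$. Then (2) becomes the smooth system
$$dX/d\tau=u,\qquad du/d\tau=\sigma\mathsf F(X)u .$$
The trajectory tends exponentially to the equilibrium $(X_0,0)$ as $\tau\to-\infty$. The linearization there has exactly one eigenvalue with positive real part, namely $\mathcal E$, and it is simple. So the trajectory lies on the one-dimensional strong unstable manifold.

**(II) At any fixed time, the initial data of stopping trajectories form a null set in $\mathbb R^6$.** The flow (2) is Hamiltonian in the variables $\mathbf X$ and $P=\mathbf p+\mathbf A$, with Hamiltonian $V+\sigma|P-\mathbf A|$. Hence it preserves Lebesgue measure.

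Since $|\dot{\mathbf p}|\le C$, a stopping trajectory with initial $|\mathbf p|>\delta$ spends time at least $\delta/C$ in $\{0<|\mathbf p|<\delta\}$, over a bounded region of space-time. That set has seven-dimensional volume $O(\delta^3)$. So these initial data have measure $O(\delta^2)$. Now let $\delta\to0$.

**Proof of Theorem 2.** Let $D$ be a closed ball with rational centre $X_0$ and rational radius $\rho$. Let $\mathbf n$ belong to a countable dense set of unit vectors. The set
$$\mathcal U=\{A\in C_K^\infty:\ \mathbf n\cdot E>|\mathbf n\times B|\text{ on }10D\}$$
is open. By Lemma 8 and Fatou's lemma, the sets
$$\{A\in\mathcal U:\ |\mathcal R(A)\cap D|\ge1/l\},\qquad l\in\mathbb N,$$
are closed in $\mathcal U$. Every $A$ that fails to be non-returning lies in one of these countably many sets.

It therefore suffices to approximate each $A\in\mathcal U$ by potentials with $|\mathcal R\cap D|=0$. After a small dilation we may assume that $\operatorname{supp}A$ lies in the interior of $K$.

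Put $T_1=T_0+2\rho$ and $T_2=T_1+\eta$, with $\eta<\rho$ small. Let $\zeta(T)$ increase smoothly from $0$ to $1$ on $[T_1,T_2]$. Let $\chi(\mathbf X)$ equal $1$ within distance $6\rho$ of $\mathbf X_0$ and vanish beyond $7\rho$. For $\theta=(y,k)\in\mathbb R^6$, define
$$A_\theta(T,\mathbf X)=A\bigl(T,\mathbf X-\zeta(T)y\bigr)-\bigl(\zeta'(T)\chi(\mathbf X)\,k\cdot\mathbf X,\ 0\bigr).$$
For fixed $\eta$, we have $A_\theta\in\mathcal U$ for small $\theta$, and $A_\theta\to A$ as $\theta\to0$.

Consider a trajectory born in $D$. It does not depend on $\theta$ before $T_1$. On $[T_1,T_2]$ it stays where $\chi=1$, and it has $|\mathbf p|\ge c>0$. On that interval $(\mathbf X,P-\zeta k)$ solves an equation that does not contain $\zeta'$. The right side of this equation has derivatives in the state and in $\theta$ that are bounded independently of $\eta$. Hence the map
$$\theta\mapsto\bigl(\mathbf X(T_2)-y,\ P(T_2)\bigr)$$
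has derivative $\operatorname{diag}(-I,I)+O(\eta)$. It is a local diffeomorphism once $\eta$ is small.

After $T_2$, the curve $(\mathbf X-y,P)$ is a trajectory of the original potential $A$. By (I) and (II), for each $X\in D$ the small $\theta$ with $X\in\mathcal R(A_\theta)$ form a null set. By Fubini's theorem, $|\mathcal R(A_\theta)\cap D|=0$ for almost every small $\theta$.

The whole construction preserves the condition $\mathbf A=0$. ∎

## 6. Decay over macroscopic times

We use the standard propagation theorem for semiclassical systems without eigenvalue crossings.

> Let $\mathsf h(T,\mathbf X,P)$ be a Hermitian matrix symbol whose derivatives of order at least one are bounded. Suppose it has exactly two eigenvalues $\lambda_\pm$, with $\lambda_+-\lambda_-\ge c\langle P\rangle$. Let $\psi$ be an $L^2$-bounded solution of $ih\partial_T\psi=\mathsf h^w\psi$, initially microlocalized in a compact set $Z$ up to $O(h^\infty)$. Then, for bounded times, $\psi$ is microlocalized up to $O(h^\infty)$ in the union of the images of $Z$ under the Hamiltonian flows of $\lambda_\pm$. This holds uniformly for families obeying the same bounds.

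The theorem follows by splitting $\psi$ with almost invariant projections and applying Egorov's theorem to each part [BG, PST].

**Lemma 9.** If $\phi\in C_c^\infty(\Omega\setminus\mathcal R(A))$, then for all $t,s,N$ and $q\in\{1,\infty\}$,
$$\|\tilde R_\phi(t)\tilde R_\phi(s)\|_q\le C_{N,\phi}\,\varepsilon^{-3/q}\langle t-s\rangle^{-N}. \tag{12}$$

*Proof.* We may assume that $\varepsilon$ is small and, by taking adjoints, that $0\le t-s\le C/\varepsilon$. By a finite partition of unity, we may replace the earlier factor by $R=\operatorname{Op}(b)$, with $b$ supported within distance $\eta$ of a point $X_0\in\operatorname{supp}\phi$. The number $\eta=\eta(X_0)\le\rho$ is chosen below. For $t-s\le\eta/\varepsilon$, Lemma 7 applies.

For later times, let $\psi(t)=U(t,s)R(s)\varphi$ with $\|\varphi\|=1$. In macroscopic variables, with $h=\varepsilon^2$, it solves $ih\partial_T\psi=\mathsf h_0^w\psi$, where
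$$\mathsf h_0=V+\alpha\cdot\mathbf p+\varepsilon m\beta,\qquad\mathbf p=P-\mathbf A .$$
Here $\mathbf p$ is the symbol of $\varepsilon\boldsymbol\pi$.

Up to time $t_1=s+\eta/\varepsilon$ we can replace $U$ by $U'$, as in Lemma 7, with error $O(\varepsilon^\infty)$. Apply Lemma 6 in the direction $\mathbf n$ with $v=d/2$, and in the six coordinate directions with $v=-C$. Smooth cutoff functions of $\varepsilon\,\mathbf e\cdot\boldsymbol\pi'$ are $h$-pseudodifferential operators, because they are gauge transforms of Fourier multipliers. Together with finite propagation speed, this shows that $\psi(t_1)$ is microlocalized up to $O(h^\infty)$ in
$$Z=\{|\mathbf X-\mathbf X_0|\le C\eta,\quad|\mathbf p|\le C\eta,\quad\mathbf n\cdot\mathbf p\ge d\eta/4\},$$
with $C$ independent of $\eta$.

By Lemma 8, we can choose $\eta$ so that no trajectory starting from $Z$ stops. By compactness, these trajectories satisfy $|\mathbf p|\ge c>0$ until the field ends, uniformly in $\varepsilon t_1$.

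Choose a smooth $\vartheta\ge0$, supported in $|\mathbf p|<c/4$, with $\vartheta(0)>0$. The symbol $\mathsf h=\mathsf h_0+\vartheta(\mathbf p)\beta$ satisfies the hypotheses of the propagation theorem, uniformly in $\varepsilon$. For small $\varepsilon$, its flows from $Z$ stay in $|\mathbf p|>c/2$.

So the solution for $\mathsf h$ with data $\psi(t_1)$ solves the original equation up to $O(h^\infty)$. By Duhamel's formula, $\psi(t)$ is microlocalized in a compact subset of $\{|\mathbf p|\ge c/2\}$.

The operator $\varepsilon^2(1+\boldsymbol\pi^2)$ is elliptic on that set. Hence $\|(1+\boldsymbol\pi^2)^{-N}\psi(t)\|\le C_N\varepsilon^{2N}$. Lemma 4 gives $\|R_\phi(1+\boldsymbol\pi^2)^N\|_q\le C_N\varepsilon^{-3/q}$. Since $t-s\le C/\varepsilon$, (12) follows. ∎

By Lemma 7, (12) also holds for every $\phi$ supported in a single ball $D(X_j)$, whether or not that ball meets $\mathcal R(A)$.

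## 7. The traces are local

For a constant field $F$ in a linear gauge, let $U_F$ be the propagator and $R_F=\operatorname{Op}(r_F)$. For $k\ge2$, put $t_1=0$ and define
$$f_k(F)=\int_{\mathbb R^{k-1}}\operatorname{tr}\bigl[\omega\,R_F(t_1)U_F(t_1,t_2)R_F(t_2)\cdots R_F(t_k)U_F(t_k,t_1)\bigr]\,dt_2\cdots dt_k .$$
This is gauge invariant.

Some consecutive pair of times differs by at least $\max_i|t_i|/k$. Apply (9) to that pair, and use Lemma 5(2) and the local bounds in the proof of Lemma 4. For bounded $F$, the integrand is then $O\bigl(d^M\langle\max_i|t_i|\rangle^{-N}\bigr)$ for all $M$ and $N$. In particular,
$$|f_k(F)|\le C_M\,d(F)^M\le C_M|F|^M. \tag{13}$$

**Lemma 10.** The function $f_k$ is continuous. If $\phi\in C_c^\infty(\Omega)$ satisfies (12), then
$$\varepsilon^4\operatorname{tr}Q_\phi^k\to\int\phi(X)^kf_k(F(X))\,dX .$$

*Proof.* Expand $Q_\phi^k$ as an integral over times $T/\varepsilon+t_i$, with $t_1=0$. Then $\varepsilon^4\operatorname{tr}Q_\phi^k=\int I_\varepsilon\,dT\,dt_2\cdots dt_k$, where
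$$I_\varepsilon=\varepsilon^3\operatorname{tr}\prod_{i=1}^k\tilde R_\phi(T/\varepsilon+t_i).$$
The variable $T$ ranges over a bounded set, and (12) gives $|I_\varepsilon|\le C_N\langle\max_i|t_i|\rangle^{-N}$. So it suffices to find the limit of $I_\varepsilon$ for fixed $T$ and $t_i$.

Insert $\varepsilon^3=\int\omega(\cdot-\mathbf X/\varepsilon)\,d\mathbf X$ in front of the first factor $R_\phi(T/\varepsilon)$. By Lemma 4, the resulting integrand is $O(\langle\mathbf X\rangle^{-4})$.

For fixed $X=(T,\mathbf X)$, translate $X/\varepsilon$ to the origin and gauge away the constant $\varepsilon^{-1}A(X)$. The potential then converges in $C^\infty_{\rm loc}$ to a linear potential with field $F(X)$. Consequently:

- The propagators converge strongly, by Duhamel's formula and finite propagation speed.
- The operators $R_\phi$ are uniformly bounded and converge strongly to $\phi(X)R_{F(X)}$.
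- The kernel of $\omega R_\phi$ converges in Schwartz space, so this factor converges in trace norm.

Hence the trace converges to $\phi(X)^k$ times the integrand defining $f_k(F(X))$. Dominated convergence gives the limit. The same argument, applied to convergent constant fields, proves that $f_k$ is continuous. ∎

**Proposition 11.** If $A$ is non-returning, then $\varepsilon^4\operatorname{tr}Q^k\to\int f_k(F(X))\,dX$ for all $k\ge2$.

*Proof.* Fix $J$. The set $\mathcal R(A)\cap\bigcup_{j\le J}\operatorname{supp}\chi_j$ is compact and null. Choose a smooth $\theta$ with $0\le\theta\le1$ that vanishes near this set and equals $1$ outside a set of small measure. Put $\phi=\theta\sum_{j\le J}\chi_j$. Then
$$Q-Q_\phi=Q'+\sum_{j>J}Q_{\chi_j}+\sum_{j\le J}Q_{(1-\theta)\chi_j}.$$
By (7), (10), and Lemma 10 applied to each $(1-\theta)\chi_j$,
$$\limsup_{\varepsilon\to0}\varepsilon^2\|Q-Q_\phi\|_2\le C\sum_{j>J}d_j^5+\sum_{j\le J}\Bigl(\int(1-\theta)^2\chi_j^2f_2(F)\,dX\Bigr)^{1/2}.$$
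The right side is arbitrarily small if we first choose $J$ and then $\theta$.

Derivatives of $\theta$ enter the seminorms $|\cdot|$ only with a factor $\varepsilon$. So Lemma 7 bounds $\limsup_{\varepsilon\to0}(\|Q_\phi\|+\varepsilon^2\|Q_\phi\|_2)$ independently of $J$ and $\theta$. Together with (11) and Hölder's inequality, this gives
$$\limsup_{\varepsilon\to0}\varepsilon^4|\operatorname{tr}Q^k-\operatorname{tr}Q_\phi^k|\le C_k\limsup_{\varepsilon\to0}\varepsilon^2\|Q-Q_\phi\|_2 .$$
Lemmas 9 and 10 apply to $\phi$. Finally, let $\phi\to\mathbf 1_\Omega$ in measure, and note that $f_k(F)=0$ outside $\Omega$ by (13). ∎

## 8. The densities

**Proposition 12.** $f_{2n}=2w_n$ for all $n\ge1$.

*Proof.* **Parallel fields.** Let $E=\mathcal Ee_3$ and $B=\pm\mathcal Be_3$, with $\mathcal E,\mathcal B>0$. Use the gauge $V=0$, $\mathbf A=\frac12B\times x-Et$.

All operators commute with translations in $x_3$, whose momentum we call $p$, and with the transverse magnetic translations. On each $p$-fibre they therefore act only on the spin and on the oscillator pair $(\boldsymbol\pi_1,\boldsymbol\pi_2)$. Let $\operatorname{tr}'$ be the trace on this reduced space. The Landau degeneracy gives
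$$\operatorname{tr}(\omega\,\cdot)=\frac{\mathcal B}{4\pi^2}\int dp\ \operatorname{tr}'(\cdot).$$

The fibre Hamiltonian is $\alpha_3(p+\mathcal Et)+\mathsf M$, where $\mathsf M=\alpha_1\boldsymbol\pi_1+\alpha_2\boldsymbol\pi_2+\beta m$ anticommutes with $\alpha_3$. On the reduced space, $\mathsf M^2$ has eigenvalues $m^2+2l\mathcal B$. Their multiplicity is $2$ for $l=0$ and $4$ for $l\ge1$.

Let $u(p)$ solve $i\mathcal Eu'=(\alpha_3p+\mathsf M)u$ with $u(0)=1$. Write $r(p+\mathcal Et)$ and $G(p+\mathcal Et)$ for the fibres of $\operatorname{Op}(r_F)$ and $\operatorname{Op}(G_F)$. The trace norm of $r(p)$ decreases rapidly in $p$. The definition of $f_k$ becomes
$$f_k=\frac{\mathcal E\mathcal B}{4\pi^2}\operatorname{tr}'\mathsf q^k,\qquad\mathsf q=\frac1{\mathcal E}\int u(p)^*r(p)u(p)\,dp .$$

For a constant field, (4) reads $\mathcal D\operatorname{Op}(G_F)=\operatorname{Op}(r_F)$. Hence $u^*ru=\mathcal E\frac d{dp}(u^*Gu)$. By Lemma 5(1), $G(p)\to\pm\alpha_3/2$ as $p\to\pm\infty$, in matrix elements between Hermite functions. Since $u(p)$ preserves the finite-dimensional eigenspaces of $\mathsf M^2$, we obtain
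$$\mathsf q=P^{\rm out}-P^{\rm in},\qquad P^{\rm out}=\lim_{p\to\infty}u^*\tfrac{1+\alpha_3}2u,\qquad P^{\rm in}=\lim_{p\to-\infty}u^*\tfrac{1-\alpha_3}2u .$$

The eigenspace $\mathsf M^2=\mu^2$ splits into two-dimensional blocks with Hamiltonian $\sigma_3\mathcal Et+\mu\sigma_1$. The Landau–Zener formula [Z] states that the probability of keeping the same value of $\sigma_3$ from $t=-\infty$ to $t=\infty$ is $e^{-\pi\mu^2/\mathcal E}$. On each block, $P^{\rm out}$ and $P^{\rm in}$ have rank one, so
$$\mathsf q^2=1-\operatorname{tr}(P^{\rm out}P^{\rm in})=e^{-\pi\mu^2/\mathcal E}.$$
Summing over the levels gives $\operatorname{tr}'\mathsf q^{2n}=2\coth(n\pi\mathcal B/\mathcal E)e^{-n\pi m^2/\mathcal E}$. This proves the claim for parallel fields.

**General fields.** Let $\Lambda$ be a proper orthochronous Lorentz transformation, and put $g(F)=f_k(F)-f_k(\Lambda^*F)$. By covariance of the Dirac equation, the scattering operators of $A$ and $\Lambda^*A$ are conjugate by a unitary that commutes with $P_\pm$. So the two values of $\operatorname{tr}Q^k$ agree.

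By Theorem 2, both $A$ and $\Lambda^*A$ are non-returning for a dense set of $A\in C_K^\infty$. Proposition 11 and the continuity of $g$ then give
$$\int g(F(X))\,dX=0\qquad\text{for every }A\in C_c^\infty .$$

We finish with the usual oscillation argument for null Lagrangians. Take $A$ with constant field $F_0$ on a ball. Add $j^{-1}\zeta(X)\theta(jX^\mu)$ to its component $A_\nu$, where $\mu\ne\nu$, $\theta$ is smooth and $1$-periodic, and $\zeta$ is supported in the ball. Let $j\to\infty$, and then let $\zeta$ tend to the indicator of the ball. We obtain
$$\int_0^1g\bigl(F_0+\theta'(u)\,dX^\mu\wedge dX^\nu\bigr)du=g(F_0).$$
Letting $\theta'$ approach two-valued functions of mean zero shows that $g$ is affine in each of the six coordinates of $F$. Hence $g$ is a polynomial. By (13) it vanishes to infinite order at $0$, so $g=0$.

Thus $f_k$ is Lorentz invariant. Every $F$ with $E\cdot B\ne0$ is Lorentz equivalent to a parallel field, and the remaining $F$ follow by continuity. ∎

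## 9. Proof of Theorem 1

We have
$$Q^2=P_-S^*P_+SP_-+P_+S^*P_-SP_+ .$$
So (11) gives $\mathbb E\mathcal N=\sum_j\nu_j\le\|Q\|_2^2=O(\varepsilon^{-4})$ for every $A$.

As in [H], we use the index of a pair of projections [ASS]. The two summands of $Q^2$ have the same eigenvalues in $(0,1)$, with multiplicity. Their multiplicities at $1$ differ by the Fredholm index of $P_-SP_-$ on $\operatorname{ran}P_-$.

For fixed $\varepsilon$, the operator $S$ is norm continuous along the path $gA$, $0\le g\le1$, and $Q$ is compact along this path. So the index is zero. Electrons and positrons are therefore created in equal numbers, and
$$\operatorname{tr}Q^{2n}=2\sum_j\nu_j^n .$$
Part **(a)** now follows from Propositions 11 and 12.

By (a), the measures $\varepsilon^4\sum_j\nu_j\delta_{\nu_j}$ on $[0,1]$ converge weakly to a measure $\mu$ with $\int\nu^{n-1}d\mu=W_n$. Put $\nu_*=e^{-\pi m^2/\max\mathcal E}<1$. Since $W_n\le W_1\nu_*^{n-1}$, the measure $\mu$ is supported in $[0,\nu_*]$. By (1), for every real $\theta$,
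$$\varepsilon^4\log\mathbb Ee^{\theta\mathcal N}\to\Lambda(\theta):=\int\nu^{-1}\log\bigl(1+(e^\theta-1)\nu\bigr)\,d\mu(\nu).$$
Expanding the logarithm gives the series in (b).

By (1), $\mathcal N$ is a sum of independent Bernoulli variables. So Lindeberg's theorem gives the normal limit.

The function $\Lambda$ is finite and smooth on $\mathbb R$. By the Gärtner–Ellis theorem, $\varepsilon^4\mathcal N$ satisfies a large deviation principle with speed $\varepsilon^{-4}$, whose rate function $I$ is the Legendre transform of $\Lambda$. This function is lower semicontinuous, equals $+\infty$ on $(-\infty,0)$, and satisfies $I(0)=-\Lambda(-\infty)=W$. This proves **(b)**.

For (c), rescaling space-time by $m$ maps the parameters $(m,A,\varepsilon)$ to $(1,A/m^2,\varepsilon/m)$. So for $m\ge1$, (11) gives $\|Q\|\le C(A)/m^2$. For $m\ge m_0(A)$, all $\nu_j$ therefore lie in $[0,\frac12]$. The function $\nu^{-1}\log(1-\nu)$ is continuous there, so
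$$\varepsilon^4\sum_j\log(1-\nu_j)\to\int\nu^{-1}\log(1-\nu)\,d\mu=-W .$$
This proves **(c)**. ∎

## 10. Proof of Theorem 3

The field is static and nonzero for $0\le T\le\ell$, so $W_1\ge c\ell$. The upper bound reflects the Pauli principle: conservation of angular momentum limits the number of available states. Below, $C$ is independent of $\ell$, and $o(\cdot)$ refers to $\varepsilon\to0$ at fixed $\ell$.

Put $\phi(T)=\lambda(T-1)\lambda(\ell-1-T)$, which is supported in $[0,\ell]$. Only Whitney balls that meet two time intervals of length $2$ contribute to $Q_{1-\phi}$. So (7) and Lemma 7 give
$$\|Q-Q_\phi\|_2\le C\varepsilon^{-2}+o(\varepsilon^{-2}).$$
Let $\mathbf J$ be the total angular momentum, and put $\Theta=\mathbf 1(\varepsilon|\mathbf J|\le L)$ with $L\ge1$. This projection commutes with $H(t)$ and $H_0$.

**Large angular momenta.** Let $R=R_{\phi\chi_j}$. The operator $(\varepsilon^2\mathbf J^2)^3R$ has a regular kernel with seminorms $O(d_j^M)$. Moreover,
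$$\|(1-\Theta)Q_{\phi\chi_j}\|_2^2\le2L^{-6}\iint_{t\ge s}\|(\varepsilon^2\mathbf J^2)^3R(t)U(t,s)R(s)\|_1\,ds\,dt .$$
By Lemma 7 and $\sum_j d_j^4\le C\ell$,
$$\|(1-\Theta)Q_\phi\|_2\le C\ell L^{-3}\varepsilon^{-2}. \tag{14}$$

**Small angular momenta.** Let $H=H_0+v_\varepsilon$, with $v_\varepsilon(x)=\varepsilon^{-1}v(\varepsilon x)$, be the static Hamiltonian. Choose a smooth $f$ with $f=0$ on $(-\infty,-m]$ and $f=1$ on $[m,\infty)$. Put
$$Y=f(H)-f(H_0)=f(H)-P_+ .$$
Since $\mathbf A=0$, Lemma 5(1) gives $\|\Pi-P_++\frac12\|_2=O(\varepsilon^{-3/2})$. Also, $f(H)$ is conserved on the support of $\phi$. Using (6) and integrating by parts, we find that, in Hilbert–Schmidt norm,
$$Q_\phi=\int\varepsilon\phi'(\varepsilon t)\tilde Y(t)\,dt+o(\varepsilon^{-2}).$$
Hence $\|\Theta Q_\phi\|_2\le C\|\Theta Y\|_2+o(\varepsilon^{-2})$.

Let $v$ be supported in $|\mathbf X|\le r$. Put $\zeta=\mathbf 1(\varepsilon|x|\le r+2)$ and $p=|-i\nabla|$. Spherical Bessel functions satisfy $\int_0^a u^2j_l(u)^2du\le Ca$ uniformly in $l$, by the Agmon–Hörmander bound [AH]. Summing over the $O(L^2\varepsilon^{-2})$ angular channels gives
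$$\|\Theta\,\zeta\,g(p)\|_2^2\le CL^2\varepsilon^{-3}\int_0^\infty|g|^2. \tag{15}$$

Let $\kappa_\varepsilon=\kappa(\varepsilon p)$, with $\kappa$ as in Lemma 5. Split
$$Y=Y\kappa_\varepsilon\zeta+Y(1-\kappa_\varepsilon)+Y\kappa_\varepsilon(1-\zeta).$$

*First term.* Since $\|Y\|\le C$, (15) gives $\|\Theta Y\kappa_\varepsilon\zeta\|_2\le CL\varepsilon^{-2}$.

*Second term.* The function $|y|\,(f(x)-f(y))/(x-y)$ is bounded on $\mathbb R^2$. It therefore acts boundedly on Hilbert–Schmidt operators, as a multiplier with respect to the spectral measures of $H$ and $H_0$. Hence, by (15),
$$\|\Theta Y(1-\kappa_\varepsilon)\|_2\le C\|\Theta\,v_\varepsilon|H_0|^{-1}(1-\kappa_\varepsilon)\|_2\le CL\varepsilon^{-2}.$$

*Third term.* Write $f'(x)=\int g(t)e^{itx}dt$, where $g$ is Schwartz. Then
$$Y=\int g(t)\int_0^1e^{iutH}v_\varepsilon e^{i(1-u)tH_0}\,du\,dt .$$
The norm $\|v_\varepsilon e^{itH_0}\kappa_\varepsilon(1-\zeta)\|_2$ is $O(\varepsilon^{-4})$ for all $t$. For $|t|\le1/\varepsilon$ it is $O(\varepsilon^\infty)$, by finite propagation speed and the rapid decay of the kernel of $\kappa_\varepsilon$. So the third term is $O(\varepsilon^\infty)$ in Hilbert–Schmidt norm.

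Combining these bounds with (14),
$$\limsup_{\varepsilon\to0}\varepsilon^2\|Q\|_2\le C(L+\ell L^{-3}).$$
Take $L=\ell^{1/4}$ and use $\mathbb E\mathcal N\le\|Q\|_2^2$. ∎
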